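\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\RR{\mathbb R}
\newcommand\p{\partial}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\DD{\mathbb D}
\newcommand\EE{\mathbb E}
\newcommand\pP{\mathbf P}
\newcommand\iI{\mathbf I}
\newcommand\mm{\mathbf m}
\newcommand\dd{\mathrm d}
\newcommand\ddt{\frac{\dd}{\dd t}}
\newcommand\jb[1]{\langle #1\rangle}
\newcommand\dn[1]{[\![#1]\!]}
\newcommand\en[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Euler--Poisson limit for all time]
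{Compressible Euler--Poisson Limit from the Vlasov--Poisson--Boltzmann System: Convergence for All Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The small irrotational flows of the electron Euler--Poisson system in $\RR^3$ are derived from the hard sphere Vlasov--Poisson--Boltzmann system on the whole time axis. The amplitude of the data does not depend on the Knudsen number $\eps$, and the data need not be in local equilibrium. The kinetic solution is global for every $0<\eps\le1$, and its fluid fields converge at the rate $\eps$, uniformly in $t\ge0$ and $x\in\RR^3$. The theorem of Guo and Jang covered times up to $\eps^{-m}$, $m<\frac12$. The proof rests on a global energy estimate, uniform in $\eps$, around a damped Euler--Poisson flow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vlasov--Poisson--Boltzmann System}
A gas of electrons in a fixed uniform background of ions is described, in the compressible Euler scaling, by
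\begin{equation}\label{VPB}
\begin{cases}
\p_tF_\eps+v\cdot\nabla_xF_\eps+E_\eps\cdot\nabla_vF_\eps=\frac1\eps Q(F_\eps,F_\eps),\\
\dv E_\eps=\int_{\RR^3}F_\eps\,\dd v-1,\qquad \operatorname{curl}E_\eps=0,\\
(F_\eps,E_\eps)|_{t=0}=(F_{\eps,0},E_{\eps,0}).
\end{cases}
\end{equation}
The unknowns are the distribution function $F_\eps(t,x,v)\ge0$ and the electric force $E_\eps(t,x)$, with $t\ge0$ and $x,v\in\RR^3$. The parameter $\eps\in(0,1]$ is the Knudsen number. We use the symmetrized hard sphere operator
\[
Q(f,g)=\frac12\int_{\RR^3}\int_{\mathbb S^2}|(v-v_*)\cdot\sigma|\,\{f'g_*'+f_*'g'-fg_*-f_*g\}\,\dd\sigma\dd v_*,
\]
where $f'=f(v')$, $f_*=f(v_*)$, $f'_*=f(v'_*)$ and
\[
v'=v-((v-v_*)\cdot\sigma)\sigma,\qquad v_*'=v_*+((v-v_*)\cdot\sigma)\sigma .
\]

As $\eps\to0$ one expects $F_\eps$ to approach a local Maxwellian
\[
M_{n,u,T}(v)=\frac{n}{(2\pi T)^{3/2}}\exp\Big(-\frac{|v-u|^2}{2T}\Big)
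\]
whose parameters solve the Euler--Poisson system. For isentropic flows, $T=n^{2/3}$, this system reads
\[
\p_tn+\dv(nu)=0,\qquad \p_tu+u\cdot\nabla u+\tfrac1n\nabla n^{5/3}=E,\qquad \dv E=n-1,
\]
with $\operatorname{curl}E=0$. Let $\Pi=\nabla\Delta^{-1}\dv$ be the projection on gradient fields. An irrotational flow is determined by the pair $W=(u,E)$, which solves
\begin{equation}\label{EP}
\begin{cases}
\p_tu+\nabla\big(\frac12|u|^2+\frac52n^{2/3}\big)=E,\qquad \p_tE+\Pi(nu)=0,\\
n=1+\dv E,\qquad \Pi u=u,\qquad \Pi E=E.
\end{cases}
\end{equation}
For any pair $W=(u,E)$ we write $M[W]=M_{n,u,n^{2/3}}$ with $n=1+\dv E$. Small solutions of \eqref{EP} exist for all time. The question studied here is whether they describe \eqref{VPB} for all time.

\subsection{Notations}
Let $\mu=M_{1,0,1}$, $\jb v=(1+|v|^2)^{1/2}$ and $\nabla=\nabla_x$. For functions of $v$ we set
\[
(f,g)_\mu=\int fg\,\mu^{-1}\dd v,\qquad |f|_0^2=(f,f)_\mu,\qquad |f|_\pm=|\jb v^{\pm1/2}f|_0 .
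\]
With $\p^\alpha_\beta=\p_x^\alpha\p_v^\beta$, the spaces $X^l$ and $X^l_\pm$ are defined by the norms
\[
\|f\|_l^2=\sum_{|\alpha|+|\beta|\le l}\int|\p^\alpha_\beta f|_0^2\,\dd x,\qquad
\|f\|_{l,\pm}^2=\sum_{|\alpha|+|\beta|\le l}\int|\p^\alpha_\beta f|_\pm^2\,\dd x .
\]
The scalar products of $L^2(\RR^3_x)$ and of $X^0$ are both written $(\cdot,\cdot)$. The conserved moments and the macroscopic projection are
\[
\mm f=\int\phi f\,\dd v\in\RR^5,\qquad \pP f=\mu\,\phi\cdot\mm f,\qquad \phi=\Big(1,v,\frac{|v|^2-3}{\sqrt6}\Big).
\]
The linearized collision operator is $Lf=-2Q(\mu,f)$. With $\mathsf A=v\otimes v-\frac13|v|^2I$ and $\mathsf B=\frac12(|v|^2-5)v$, the viscosity and the heat conductivity at equilibrium are the positive numbers
\[
\nu=\tfrac1{10}\sum_{i,j}(L^{-1}(\mu\mathsf A_{ij}),\mu\mathsf A_{ij})_\mu,\qquad
\kappa=\tfrac13\sum_i(L^{-1}(\mu\mathsf B_i),\mu\mathsf B_i)_\mu .
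\]
A plasma wave with wave vector $\xi$ will have frequency $\omega(\xi)$ and damping rate $\eps\Lambda(\xi)$, where
\begin{equation}\label{symbols}
\omega(\xi)=\sqrt{1+\tfrac53|\xi|^2},\qquad
\Lambda(\xi)=\frac{2\nu}3|\xi|^2+\frac{2\kappa}9\,\frac{|\xi|^4}{\omega(\xi)^2}.
\end{equation}
The same letters denote the corresponding Fourier multipliers.

We fix $p>1$ and measure functions of $(t,x)$ by
\[
\dn W_k=\sup_{t\ge0}\big\{\|W(t)\|_{H^k}+\jb t^{p}\|W(t)\|_{W^{k,\infty}}\big\}.
\]
The constants in $\lesssim$, the large constants $C$ and the small constants $\lambda>0$ never depend on $\eps$, on $t$, or on the amplitude $\delta$ below.

\subsection{Main Theorems}
The limiting flows are supplied by the following theorem of Guo \cite{G98}, which is also the starting point of \cite{GJ}.

\smallskip
{\it Let $1<p<\frac32$ and $k\in\mathbb N$. Let $\rho_0,u_0\in C_c^\infty(\RR^3)$ satisfy $\int\rho_0\,\dd x=0$ and $\operatorname{curl}u_0=0$. For small $s>0$, the solution $W$ of \eqref{EP} with $(n,u)|_{t=0}=(1+s\rho_0,su_0)$ is global, and $\dn W_k\le Cs$.}
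\smallskip

We use nothing about $W$ except the equation and the smallness of $\dn W_k$. Our first theorem gives global solutions of \eqref{VPB} with an amplitude independent of $\eps$, and describes them up to $O(\eps)$ at all times after the initial layer.

\begin{theorem}\label{theorem1}
Let $N\ge4$ be an integer and $p>1$. There are $k_0\in\mathbb N$ and $\delta_0,c_0,C>0$, depending only on $N$ and $p$, with the following property. Let $0<\delta\le\delta_0$, let $W=(u,E)$ be a global solution of \eqref{EP}, and let $\Psi_0(x,v)$ be given, with
\[
\dn W_{k_0}\le\delta,\qquad \pP\Psi_0=0,\qquad \|\Psi_0\|_{N+2}\le\delta .
\]
Let $0<\eps\le1$. Suppose that $F_{\eps,0}\ge0$ and $E_{\eps,0}$ satisfy the second line of \eqref{VPB} and
\begin{equation}\label{data}
\|F_{\eps,0}-M[W(0)]-\Psi_0\|_N+\|E_{\eps,0}-E(0)\|_{H^N}\le\eps\delta .
\end{equation}
Then \eqref{VPB} has a unique global solution with
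\[
(F_\eps-\mu,E_\eps)\in C([0,\infty);X^N\times H^N),\qquad F_\eps-\mu\in L^2_{\rm loc}([0,\infty);X^N_+),
\]
and $F_\eps\ge0$. With $V(t)=e^{-\eps t\Lambda}W(t)$, we have for all $t\ge0$
\begin{gather}
\|F_\eps(t)-M[V(t)]\|_N\le C\delta\,(\eps+e^{-c_0t/\eps}),\label{main1}\\
\|\mm(F_\eps(t)-M[V(t)])\|_{H^N}+\|E_\eps(t)-e^{-\eps t\Lambda}E(t)\|_{H^N}\le C\delta\,\eps .\label{main2}
\end{gather}
\end{theorem}

In particular, one fixed datum $M[W(0)]+\Psi_0\ge0$ may be used for all $\eps$. The second theorem is the hydrodynamic limit.

\begin{theorem}\label{theorem2}
Fix $W$ and $\Psi_0$ as in Theorem \ref{theorem1}, and let $(F_\eps,E_\eps)$, $0<\eps\le1$, be a family of solutions given by that theorem.

\noindent{\rm(i)} The Euler--Poisson limit holds uniformly in time:
\begin{gather*}
\sup_{t\ge0}\,\sup_{x\in\RR^3}\big\{|\mm(F_\eps-M[W])|+|E_\eps-E|\big\}\le C\delta\,\eps,\\
\sup_{x\in\RR^3}|F_\eps-M[W]|_0\le C\delta\,(\eps+e^{-c_0t/\eps})\qquad\text{for all }t\ge0 .
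\end{gather*}

\noindent{\rm(ii)} For all $t\ge0$,
\[
\|F_\eps-M[W]\|_N+\|E_\eps-E\|_{H^N}\le C\delta\,\big(\eps(1+t)+e^{-c_0t/\eps}\big).
\]

\noindent{\rm(iii)} If $W\not\equiv0$, the rate for $F_\eps$ in {\rm(i)} and the time scale $1/\eps$ in {\rm(ii)} are sharp:
\[
\liminf_{\eps\to0}\ \frac1\eps\sup_{t\ge1,\ x\in\RR^3}|F_\eps-M[W]|_0>0,
\]
and for every $\tau>0$,
\[
\liminf_{\eps\to0}\ \big\{\|F_\eps-M[W]\|_0+\|E_\eps-E\|_{L^2}\big\}\big|_{t=\tau/\eps}>0 .
\]
\end{theorem}

Condition \eqref{data} allows vorticity and entropy variations of size $\eps\delta$. These components do not disperse, and $\eps\delta$ is the size of small data in the incompressible Navier--Stokes scaling. We do not treat larger vorticity, or kernels other than hard spheres.

\subsection{Historical Remarks}
For a neutral gas, the compressible Euler limit of classical solutions goes back to Nishida \cite{Nis} and Caflisch \cite{Caf}, and the initial layer was studied by Lachowicz \cite{Lac}. These theorems hold on bounded time intervals. In three dimensions this cannot be avoided as long as one works with smooth Euler flows, since even small ones break down \cite{Sid}. In one space dimension one can go further near wave patterns; see \cite{XZ} for rarefaction waves and \cite{CKK} for Riemann solutions with shocks.

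For electrons the situation is different. The electric field turns the acoustic equation into a Klein--Gordon equation, and Guo \cite{G98} obtained global irrotational flows by the normal form method of Shatah \cite{Sha}. At a fixed Knudsen number, \eqref{VPB} also has global solutions near $\mu$ \cite{G02,DY}, but the smallness required in those arguments degenerates as $\eps\to0$.

The closest earlier result is that of Guo and Jang \cite{GJ}. They justified a Hilbert expansion around the flows of \cite{G98}, for hard spheres and for data prepared to high order, on intervals $0\le t\le\eps^{-m}$ with $m<\frac12$. Related theorems for Vlasov--Maxwell--Boltzmann systems \cite{GX,DYY} also hold on intervals that are finite for each $\eps$. To our knowledge, it has remained open whether the kinetic solutions are global and whether the limit holds on $[0,\infty)$. Theorems \ref{theorem1} and \ref{theorem2} answer both questions, and remove the preparation of the data. At the fluid level, global estimates uniform in the viscosity were proved by Rousset and Sun \cite{RS} for the isentropic Navier--Stokes--Poisson system. We follow them in splitting the solution into an irrotational part and a remainder of size $\eps$.

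Our main tool comes from the incompressible regime. Jiang, Xu and Zhao \cite{JXZ} showed that a fluctuation of size $\eps\delta$ around $\mu$ obeys a global energy estimate that is uniform in $\eps$. They combine the microscopic dissipation $\cD$ with a macroscopic dissipation $\cC$, which is recovered from the thirteen moment equations \cite{Kaw,G04} by an interaction functional carrying a factor $\eps$. In our time variable their estimate controls
\[
\int_0^\infty\Big(\frac1\eps\cD^2+\eps\,\cC^2\Big)\dd t .
\]
The product $\cC\cD$, through which the nonlinearity is bounded, is therefore integrable with no loss in $\eps$. We prove that this estimate survives when $\mu$ is replaced by a wave of amplitude independent of $\eps$, provided that the wave decays integrably in time.

Two further steps are needed. First, the wave must solve the conservation laws up to $O(\eps)$ in $L^1(0,\infty;H^N)$. The Euler--Poisson flow fails this test, because viscosity changes it completely at times of order $1/\eps$. We apply the linear damping to its normal form. The error this causes is then $O(\eps t)$ times a cubic term, which is integrable. No dispersive estimate for a viscous or kinetic equation is required. Second, the linearized operator contains a term of size $\delta/\eps$. We remove it by using the macro-micro decomposition of the local Maxwellian, as in \cite{LYY}, at frequencies below $1/\eps$, and that of $\mu$ at higher frequencies. A related distinction between top order and lower order derivatives is made in \cite{DYY}. We also use a cubic correction of the energy from \cite{DY}.

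Section 2 constructs local solutions and the approximate solution. Section 3 contains the uniform estimate and the proof of Theorem \ref{theorem1}. Theorem \ref{theorem2} is proved in Section 4.

\section{Construction of Local and Approximate Solutions}

\subsection{Preparations}
Write $Q(f,f)=Q^+(f,f)-\mathfrak r[f]f$, where $Q^+$ is the symmetrized gain term. The following facts are classical; see \cite{CIP,GPS,G02}.

\begin{proposition}\label{known}
We have $\mathfrak r[\mu]\sim\jb v$, and $L-\mathfrak r[\mu]$ is bounded for $|\cdot|_0$. The operator $L$ is symmetric, $L\pP=0$, and
\begin{equation}\label{coercive}
(Lf,f)_\mu\ge\lambda|(\iI-\pP)f|_+^2 .
\end{equation}
Moreover $\pP Q(f,g)=0$ and
\begin{equation}\label{bilinear}
\p_vQ(f,g)=Q(\p_vf,g)+Q(f,\p_vg),\qquad |Q(f,g)|_-\lesssim|f|_0|g|_++|f|_+|g|_0 .
\end{equation}
The gain and loss terms satisfy \eqref{bilinear} separately.
\end{proposition}

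We record some consequences. Placing the factor with fewer derivatives in $L^\infty_x$ gives
\begin{equation}\label{product}
\|Q(f,g)\|_{l,-}\lesssim\|f\|_l\|g\|_{l,+}+\|f\|_{l,+}\|g\|_l,\qquad l\ge4 .
\end{equation}
Since $|\pP\p_v^\beta f|_+\lesssim|f|_0$, \eqref{coercive} and \eqref{bilinear} give, for $\beta\ne0$,
\begin{equation}\label{coercive-v}
(\p_v^\beta Lf,\p_v^\beta f)_\mu\ge\lambda|\p_v^\beta f|_+^2-C\sum_{|\beta'|<|\beta|}|\p_v^{\beta'}f|_+^2 .
\end{equation}
Integrating $f^2\dv_v(v\mu^{-1})$ by parts gives $|vf|_0\le2|\nabla_vf|_0$, so that
\begin{equation}\label{weight}
\|f\|_{l,+}\lesssim\|f\|_{l+1}.
\end{equation}
For $f,g\in H^N(\RR^3_x)$ we shall use the Sobolev inequalities
\begin{equation}\label{sobolev}
\|g\|_{W^{N-2,\infty}}+\|g\|_{L^6}\lesssim\|\nabla g\|_{H^{N-1}},\qquad
\|fg\|_{H^N}\lesssim\|f\|_{H^N}\|\nabla g\|_{H^{N-1}} .
\end{equation}

For $U\in\RR^5$ near $0$, let $M(U)$ be the Maxwellian with $\mm(M(U)-\mu)=U$, and let $M'(U)$ be its derivative in $U$. Put
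\begin{gather*}
L_Uf=-2Q(M(U),f),\qquad K(U)=M'(U)-M'(0),\\
A_j(U)z=\mm(v_jM'(U)z),\qquad \Sigma(U)=\Big(\int\phi\otimes\phi\,M(U)\,\dd v\Big)^{-1}.
\end{gather*}
Let $Y^l_\pm$ be the space of functions of $v$ with $|\p_v^\beta f|_\pm<\infty$ for $|\beta|\le l$. Near $0$ the temperature is less than $2$, so $U\mapsto M(U)$ is smooth with values in every $Y^l_+$.

\begin{lemma}\label{maxwellian}
Fix $l$. The following holds for $U$ near $0$.

\noindent{\rm(i)} $M'(0)z=\mu\phi\cdot z$, $\pP K(U)=0$, $L_UM'(U)=0$ and $\Sigma(0)=I$. The matrices $\Sigma(U)A_j(U)$ are symmetric.

\noindent{\rm(ii)} $L_U$ is an isomorphism from $Y^l_+\cap\ker\pP$ onto $Y^l_-\cap\ker\pP$, and its inverse is smooth in $U$.
\end{lemma}

\begin{proof}
The function $\log M(U)$ is a linear combination of the components of $\phi$, and $\mm M'(U)z=z$. Hence $M'(U)z=M(U)\,\phi\cdot\Sigma z$, and $\Sigma A_j=\Sigma\big(\int v_j\phi\otimes\phi\,M\,\dd v\big)\Sigma$. Differentiating $Q(M,M)=0$ gives $L_UM'(U)=0$. This proves (i).

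For $0\le s\le1$, the operators $(1-s)\jb v+s(L+\pP)$ are bounded from $Y^l_+$ to $Y^l_-$. They are coercive for $|\cdot|_+$ and satisfy \eqref{coercive-v}, uniformly in $s$. By induction on $|\beta|$ they are uniformly bounded below. For $s=0$ we have an isomorphism, so $L+\pP$ is one by the method of continuity. By a Neumann series, $L_U+\pP$ has a smooth inverse for small $U$. Finally $\pP(L_U+\pP)=\pP$, which gives (ii).
\end{proof}

\subsection{Local Existence}
We need a local theorem in which the time of existence may depend on $\eps$, but the admissible size of the data does not.

\begin{proposition}\label{local}
Let $N\ge4$. There is $\delta_*>0$, and for each $\eps\in(0,1]$ there is $t_\eps>0$, with the following property. If $F_{\eps,0}\ge0$ and $E_{\eps,0}$ satisfy the second line of \eqref{VPB} and $\|F_{\eps,0}-\mu\|_N+\|E_{\eps,0}\|_{H^N}\le\delta_*$, then \eqref{VPB} has a unique solution on $[0,t_\eps]$ in the class of Theorem \ref{theorem1}, and $F_\eps\ge0$.
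\end{proposition}

\begin{proof}
We use the iteration of \cite{G02} and keep track of $\eps$. Starting from $(F^0,E^0)=(\mu,0)$, solve with the given data
\begin{gather*}
\big(\p_t+v\cdot\nabla+E^j\cdot\nabla_v+\tfrac1\eps\mathfrak r[F^j]\big)F^{j+1}=\tfrac1\eps Q^+(F^j,F^j),\\
\p_tE^{j+1}=-\Pi\int vF^j\,\dd v .
\end{gather*}
Integration along characteristics shows that $F^j\ge0$.

In the squared norms of $X^N$ and $X^N_+$, give the term $\p^\alpha_\beta$ the weight $\eta^{|\beta|}$. Set $y_j=\|F^j-\mu\|_N^2+\|E^j\|_{H^N}^2$ and $d_j=\frac1\eps\|F^j-\mu\|_{N,+}^2$. In the energy estimate, $\mathfrak r[\mu]$ produces $\lambda d_{j+1}$. The linear collision terms in which a $v$-derivative falls on $\mu$ contribute $C\eta^{1/2}(d_j+d_{j+1})$, and we fix $\eta$ so that $C\eta^{1/2}\le\lambda/8$. The remaining linear terms contribute $C_\eps(y_j+y_{j+1})$. The quadratic collision terms are estimated by \eqref{product}, and the quadratic field term as in \eqref{vlasov} below. Since $\eps\le1$, we obtain
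\[
y_{j+1}'+\lambda d_{j+1}\le C_\eps(y_j+y_{j+1})+\Big(\frac\lambda8+C\sqrt{y_j+y_{j+1}}\Big)(d_j+d_{j+1}),
\]
with $\lambda$ and $C$ independent of $\eps$.

Choose $\delta_*$ with $3C\delta_*\le\lambda/8$, and then $t_\eps$ small. By induction, $\sup y_j$ and $\frac{3\lambda}4\int d_j\,\dd t$ are at most $2\delta_*^2$ on $[0,t_\eps]$. The same estimate without derivatives, applied to differences, gives convergence of the iterates and uniqueness, after decreasing $\delta_*$ independently of $\eps$ and then $t_\eps$. Continuity in $X^N$ follows from the energy identity for the transport operator. In the limit, conservation of mass and $\p_tE_\eps=-\Pi\int vF_\eps\,\dd v$ propagate the second line of \eqref{VPB}.
\end{proof}

\subsection{The Damped Euler--Poisson Flow}
From now on the hypotheses of Theorem \ref{theorem1} are in force. In the rest of this section there are finitely many steps, each of which loses a fixed number of derivatives. An estimate with an unspecified index $k$ means that it holds for any prescribed $k$, provided that $k_0$ is large enough. We fix $k_0$ at the end of the section.

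Write \eqref{EP} as
\begin{equation}\label{EP2}
\p_tW=\cA W+\Pi\cF(W),\qquad \cA(u,E)=(\omega^2E,-u),
\end{equation}
where $\Pi$ acts on both components and, with $\rho=\dv E$,
\[
\cF(W)=-\Big(\nabla\big\{\tfrac12|u|^2+\tfrac52(1+\rho)^{2/3}-\tfrac53\rho\big\},\ \rho u\Big).
\]
The operator $\cA$ is skew for the norm $\en W^2=\|u\|_{L^2}^2+\|\omega E\|_{L^2}^2$. We split $\cF(W)=\cF_2(W,W)+\cF_3(W)$. Here $\cF_2$ is a symmetric bilinear differential operator with constant coefficients, and $\cF_3$ is a smooth function of $(W,\nabla W,\nabla^2W)$ that vanishes to third order at $0$.

The first lemma is the normal form of \cite{Sha,G98}, in a crude version which is enough for us.

\begin{lemma}\label{normal}
There are an integer $d$ and a real symmetric bilinear operator $\cB=\Pi\cB$ such that
\begin{gather}
\cB(\cA f,g)+\cB(f,\cA g)-\cA\cB(f,g)=\Pi\cF_2(f,g),\label{homological}\\
\|\cB(f,g)\|_{H^k}\lesssim\|f\|_{H^{k+d}}\|g\|_{W^{k+d,\infty}} .\label{Bbound}
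\end{gather}
\end{lemma}

\begin{proof}
The symbol of $\cA$ has eigenvalues $\pm i\omega$, with projections $\pi_\pm=\frac12(I\mp i\omega^{-1}\cA)$. Let $\mathfrak f(\xi,\xi')$ be the polynomial symbol of $\cF_2$. Define $\cB$ as $\Pi$ composed with the bilinear multiplier
\[
\mathfrak b(\xi,\xi')=\sum_{\iota,\iota_1,\iota_2=\pm}
\frac{\pi_\iota(\xi+\xi')\,\mathfrak f(\xi,\xi')[\pi_{\iota_1}(\xi)\,\cdot\,,\pi_{\iota_2}(\xi')\,\cdot\,]}
{i\{\iota_1\omega(\xi)+\iota_2\omega(\xi')-\iota\,\omega(\xi+\xi')\}} .
\]
We have
\[
(\omega(\xi)+\omega(\xi'))^2-\omega(\xi+\xi')^2=1+2\big(\omega(\xi)\omega(\xi')-\tfrac53\xi\cdot\xi'\big)\ge1 .
\]
Permuting $\xi$, $\xi'$ and $-\xi-\xi'$, we see that each denominator has modulus at least $\lambda(1+|\xi|+|\xi'|)^{-1}$. Thus $\mathfrak b$ is smooth and its derivatives grow at most polynomially. By construction $\cB$ is real and symmetric, and satisfies \eqref{homological}.

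For a large even $d$, the symbol $\jb\xi^{-d}\jb{\xi'}^{-d}\mathfrak b$ belongs to $H^4(\RR^6)$. It is therefore the Fourier transform of a kernel $\mathfrak k\in L^1(\RR^6)$, and
\[
\cB(f,g)=\Pi\iint\mathfrak k(y,y')\big[(1-\Delta)^{d/2}f(\cdot-y),(1-\Delta)^{d/2}g(\cdot-y')\big]\dd y\,\dd y' .
\]
The Leibniz rule and Minkowski's inequality give \eqref{Bbound}.
\end{proof}

\begin{lemma}\label{semigroup}
Let $Z^k$ be $H^k$ or $W^{k,\infty}$. The operators $\omega^{-2}:Z^k\to Z^k$ and $\Lambda:Z^{k+2}\to Z^k$ are bounded, and for $\tau\ge0$
\begin{gather*}
\|e^{-\tau\Lambda}f\|_{Z^k}\lesssim\|f\|_{Z^k},\qquad
\|(e^{-\tau\Lambda}-1)f\|_{Z^k}\lesssim\min(1,\tau)\|f\|_{Z^{k+2}},\\
\|\nabla^4e^{-\tau\Lambda}f\|_{H^k}\lesssim\jb\tau^{-2}\|f\|_{H^{k+4}} .
\end{gather*}
\end{lemma}

\begin{proof}
The operator $\omega^{-2}$ has an integrable kernel, and
\[
\Lambda=-\big(\tfrac{2\nu}3+\tfrac{2\kappa}{15}\big)\Delta-\tfrac{2\kappa}{25}(1-\omega^{-2}).
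\]
This gives the first assertion, and the bound on $e^{-\tau\Lambda}$ for $\tau\le1$. For $\tau\ge1$, the kernel of $e^{-\tau\Lambda}$ has the same $L^1$ norm as the kernel with symbol
\[
e^{-\tau\Lambda(\xi/\sqrt\tau)}=\exp\Big(-\frac{2\nu}3|\xi|^2-\frac{2\kappa}9\frac{|\xi|^4}{\tau+\frac53|\xi|^2}\Big).
\]
These symbols are bounded in the Schwartz class. The other two bounds follow from $e^{-\tau\Lambda}-1=-\int_0^\tau e^{-s\Lambda}\Lambda\,\dd s$ and from $\Lambda(\xi)\sim|\xi|^2$.
\end{proof}

Write $S=e^{-\eps t\Lambda}$ and $\gamma_0(t)=\delta\jb t^{-p}$. We define the damped flow by
\begin{equation}\label{W1}
W^1=(u^1,E^1)=V+Y,\qquad V=SW,\qquad Y=\cB(V,V)-S\cB(W,W).
\end{equation}
Both components of $W^1$ are gradients, and $W^1(0)=W(0)$.

\begin{proposition}\label{damped}
We have
\begin{gather}
\|(\p_t-\cA+\eps\Lambda)W^1-\Pi\cF(W^1)\|_{H^k}\lesssim\eps\gamma_0(t),\label{W1eq}\\
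\dn{W^1}_k+\dn{\p_tW^1}_k\lesssim\delta,\qquad \|Y(t)\|_{H^k}\lesssim\eps\delta,\label{W1bound}\\
\|\nabla^4W^1(t)\|_{H^k}\lesssim\delta\jb{\eps t}^{-2}+\gamma_0(t),\label{W1four}\\
\eps\int_0^\infty\big(\|\nabla W^1\|_{H^k}^2+\|\nabla\p_tW^1\|_{H^k}^2\big)\dd t\lesssim\delta^2 .\label{W1diss}
\end{gather}
\end{proposition}

\begin{proof}
Put $\Phi=\Pi\cF(W)$, so that $\|\Phi\|_{H^k}\lesssim\delta\gamma_0$. By Lemma \ref{semigroup}, $\dn V_k\lesssim\delta$. Since $Y=\cB(V-W,V+W)+(1-S)\cB(W,W)$, the two lemmas give
\begin{equation}\label{Ybound}
\|Y\|_{H^k}\lesssim\delta\min(1,\eps t)\,\gamma_0(t).
\end{equation}
By Sobolev embedding the same bound holds in $W^{k,\infty}$. This proves \eqref{W1four} and the bounds on $W^1$ and $Y$ in \eqref{W1bound}.

Let $\mathcal L=\p_t-\cA+\eps\Lambda$. From \eqref{EP2} and \eqref{homological},
\begin{align*}
\mathcal LV&=S\Phi,\\
\mathcal L\,S\cB(W,W)&=S\Pi\cF_2(W,W)+2S\cB(\Phi,W),\\
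\mathcal L\,\cB(V,V)&=\Pi\cF_2(V,V)+2\cB(S\Phi,V)+\eps\Lambda\cB(V,V)-2\eps\cB(\Lambda V,V).
\end{align*}
Hence $\mathcal LW^1-\Pi\cF(W^1)=J_1+J_2+J_3+J_4$, where
\begin{align*}
J_1&=\Pi\{\cF(V)-\cF(V+Y)\},\\
J_2&=\Pi\{(S-1)\cF_3(W)+\cF_3(W)-\cF_3(V)\},\\
J_3&=2\{\cB((S-1)\Phi,V)+\cB(\Phi,(S-1)W)+(1-S)\cB(\Phi,W)\},\\
J_4&=\eps\{\Lambda\cB(V,V)-2\cB(\Lambda V,V)\}.
\end{align*}
By \eqref{Bbound}, $\|J_4\|_{H^k}\lesssim\eps\delta\gamma_0$. By \eqref{Ybound},
\[
\|J_1\|_{H^k}\lesssim\|Y\|_{H^{k+2}}\big(\|V\|_{W^{k+2,\infty}}+\|Y\|_{W^{k+2,\infty}}\big)\lesssim\eps t\,\delta\gamma_0^2 .
\]
Each term of $J_2$ and $J_3$ is at least cubic and contains one factor $S-1$. By Lemma \ref{semigroup} and \eqref{Bbound}, they obey the same bound as $J_1$. Since $p>1$, we have $t\gamma_0\le\delta$, and \eqref{W1eq} follows.

In particular,
\begin{equation}\label{dtW1}
\|\p_tW^1-(\cA-\eps\Lambda)W^1\|_{H^k}\lesssim\gamma_0,
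\end{equation}
which gives the bound on $\dn{\p_tW^1}_k$.

Finally, $\cA$ is skew, $\Lambda\ge\frac{2\nu}3|\xi|^2$, and $S\Phi$ is $O(\delta^2)$ in $L^1(0,\infty;H^k)$. The energy estimate for $\mathcal LV=S\Phi$ therefore gives $\eps\int_0^\infty\|\nabla V\|_{H^k}^2\dd t\lesssim\delta^2$. With \eqref{Ybound} and \eqref{dtW1}, this proves \eqref{W1diss}.
\end{proof}

\subsection{The Approximate Solution}
Define fluid fields by
\begin{equation}\label{fields}
\begin{gathered}
E^a=E^1,\qquad n^a=1+\dv E^1,\qquad u^a=u^1+\eps\Lambda E^1,\\
T^a=(n^a)^{2/3}+\eps\vartheta,\qquad \vartheta=\tfrac{4\kappa}9\,\omega^{-2}\Delta\dv u^1 .
\end{gathered}
\end{equation}
Let $U(t,x)$ be given by $M(U)=M_{n^a,u^a,T^a}$. By \eqref{W1bound} and Lemma \ref{semigroup},
\begin{equation}\label{Ubound}
\dn U_k+\dn{\p_tU}_k+\dn{E^a}_k\lesssim\delta .
\end{equation}
The Chapman--Enskog correction is
\begin{equation}\label{G}
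G=-L_U^{-1}\big\{v\cdot\nabla M(U)-M'(U)\,\mm(v\cdot\nabla M(U))\big\}=\sum_j\mathcal G_j(U)\p_jU .
\end{equation}
By Lemma \ref{maxwellian}, $\pP G=0$, and the $\mathcal G_j$ are smooth with values in $(Y^{N+1}_+)^5$.

The initial layer $\Psi(s,x,v)$ solves
\[
\p_s\Psi+L_{U(0,x)}\Psi=Q(\Psi,\Psi),\qquad \Psi|_{s=0}=\Psi_0 .
\]
It exists locally by the iteration in Proposition \ref{local}, without transport or field, and $\pP\Psi=0$. With the weights $\eta^{|\beta|}$ used there, \eqref{coercive}--\eqref{coercive-v} give
\[
\frac{\dd}{\dd s}\|\Psi\|_{N+2}^2+\lambda\|\Psi\|_{N+2,+}^2\lesssim(\delta+\|\Psi\|_{N+2})\|\Psi\|_{N+2,+}^2 .
\]
So $\Psi$ is global for small $\delta$. By \eqref{weight}, there is $c_0>0$ such that
\begin{equation}\label{layer}
\|\Psi(s)\|_{N+1,+}\lesssim\|\Psi(s)\|_{N+2}\lesssim\delta e^{-2c_0s}.
\end{equation}

We set $\Psi^\eps(t)=\Psi(t/\eps)$ and
\[
F^a=M(U)+\eps G+\Psi^\eps .
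\]
The errors $h$ and $h_0$ of this approximation are defined by
\begin{equation}\label{errors}
\begin{aligned}
(\p_t+v\cdot\nabla+E^a\cdot\nabla_v)F^a-\tfrac1\eps Q(F^a,F^a)&=-\eps h,\\
\p_tE^a+\Pi(n^au^a)&=-\eps h_0 .
\end{aligned}
\end{equation}

\begin{proposition}\label{approx}
Let $\gamma(t)=\gamma_0(t)+\delta\eps\jb{\eps t}^{-2}+\frac\delta\eps e^{-c_0t/\eps}$. There is a function $\zeta\ge\gamma$ such that
\begin{gather}
\|\mm h\|_{H^N}+\|h_0\|_{H^N}\lesssim\gamma(t),\qquad \|h\|_{N,-}\lesssim\zeta(t),\label{hbound}\\
\int_0^\infty\gamma\,\dd t\lesssim\delta,\qquad \eps\int_0^\infty\zeta^2\,\dd t\lesssim\delta^2 .\label{integrable}
\end{gather}
Moreover, for all $t\ge0$,
\begin{equation}\label{close}
\|F^a-M[V]-\Psi^\eps\|_N+\|E^a-SE\|_{H^N}\lesssim\eps\delta .
\end{equation}
\end{proposition}

\begin{proof}
Estimate \eqref{close} follows from \eqref{W1bound} and \eqref{fields}--\eqref{G}.

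For functions of $(t,x)$, write $f\simeq g$ if $\|f-g\|_{H^k}\lesssim\eps\gamma(t)$. Two kinds of terms are $\simeq0$. The first is $\eps$ times an expression that is at least quadratic in $W^1$, by \eqref{W1bound}. The second is $\eps^2$ times a linear expression in $\nabla^4W^1$, by \eqref{W1four}.

\medskip\noindent{\bf (a) The fluid equations.}
Estimate \eqref{W1eq} says that
\begin{align*}
\p_tu^1+u^1\cdot\nabla u^1+\tfrac1{n^a}\nabla(n^a)^{5/3}-E^1&\simeq-\eps\Lambda u^1,\\
\p_tE^1+\Pi(n^au^1)&\simeq-\eps\Lambda E^1 .
\end{align*}
By the definition of $u^a$, the second relation gives $\eps h_0\simeq0$. Taking the divergence,
\begin{equation}\label{NS1}
\p_tn^a+\dv(n^au^a)\simeq0 .
\end{equation}
By \eqref{dtW1}, $\eps\Lambda\p_tE^1\simeq-\eps\Lambda u^1$. Also $\frac1{n^a}\nabla(n^aT^a)\simeq\frac1{n^a}\nabla(n^a)^{5/3}+\eps\nabla\vartheta$. Since $u^1$ is a gradient, \eqref{symbols} gives $-2\Lambda u^1+\nabla\vartheta=\frac43\nu\Delta u^1$. Therefore
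\begin{equation}\label{NS2}
\p_tu^a+u^a\cdot\nabla u^a+\tfrac1{n^a}\nabla(n^aT^a)-E^a\simeq\eps\nu\big(\Delta u^a+\tfrac13\nabla\dv u^a\big).
\end{equation}
By \eqref{NS1}, $(\p_t+u^a\cdot\nabla+\frac23\dv u^a)(n^a)^{2/3}\simeq0$. By \eqref{dtW1}, $\eps\p_t\vartheta\simeq\frac49\eps\kappa\Delta n^a\simeq\frac23\eps\kappa\Delta T^a$. Hence
\begin{equation}\label{NS3}
\p_tT^a+u^a\cdot\nabla T^a+\tfrac23T^a\dv u^a\simeq\tfrac23\eps\kappa\Delta T^a .
\end{equation}

\medskip\noindent{\bf (b) The kinetic equation without the layer.}
Let $\mathcal X=\p_t+v\cdot\nabla+E^a\cdot\nabla_v$. The left side of the first equation of \eqref{errors} is $\mathfrak e_1+\mathfrak e_2$, where
\begin{align*}
\mathfrak e_1&=\mathcal XM(U)+L_UG+\eps H,\qquad H=\mathcal XG-Q(G,G),\\
\mathfrak e_2&=(v\cdot\nabla+E^a\cdot\nabla_v)\Psi^\eps-\tfrac2\eps Q\big(M(U)-M(U(0))+\eps G,\Psi^\eps\big).
\end{align*}
Since $\mm G=0$ and $\mm\nabla_vG=0$, we have $\mm\mathfrak e_1=\mm\mathcal XM(U)+\eps\sum_j\p_j\mm(v_jG)$. Modulo $\simeq$, we may replace $G$ here by its linearization
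\[
-L^{-1}(\mu\mathsf A):\nabla u^a-L^{-1}(\mu\mathsf B)\cdot\nabla T^a .
\]
By isotropy, this function has stress $-\nu(\nabla u^a+(\nabla u^a)^{\top}-\frac23\dv u^a\,I)$ and heat flux $-\kappa\nabla T^a$.

Let $\mathsf J$ be the Jacobian matrix of $(n,u,T)\mapsto U$. Then $\mm\mathcal XM(U)$ is $\mathsf J(n^a,u^a,T^a)$ applied to the left sides of \eqref{NS1}--\eqref{NS3}. The linearized flux term is $-\mathsf J(1,0,1)$ applied to their right sides. Replacing one matrix by the other in that term costs $\eps$ times a quadratic expression. Thus $\mm\mathfrak e_1\simeq0$.

Both $\p_tM(U)$ and $\nabla_vM(U)$ lie in the range of $M'(U)$. By \eqref{G}, so does $\mathfrak e_1-\eps H$. Hence
\[
\mathfrak e_1=M'(U)\,\mm\mathfrak e_1+\eps\{H-M'(U)\,\mm H\}.
\]
Multiplication by $v$ maps $Y^N_+$ into $Y^N_-$. So \eqref{G}, \eqref{Ubound} and \eqref{bilinear} give
\[
\|H\|_{N,-}\lesssim\|\nabla U\|_{H^{N+1}}+\|\nabla\p_tU\|_{H^N}
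\lesssim\|\nabla W^1\|_{H^{N+4}}+\|\nabla\p_tW^1\|_{H^{N+4}} .
\]
Let $\zeta$ be $\gamma$ plus the last expression. Then $\|\mathfrak e_1\|_{N,-}\lesssim\eps\zeta$, and \eqref{integrable} follows from \eqref{W1diss} and the formula for $\gamma$.

\medskip\noindent{\bf (c) The layer.}
We have $\|U(t)-U(0)\|_{W^{N,\infty}}\lesssim\delta t$. By \eqref{layer},
\[
\|\mm\mathfrak e_2\|_{H^N}\lesssim\|\mathfrak e_2\|_{N,-}\lesssim\delta(1+t/\eps)e^{-2c_0t/\eps}\lesssim\eps\gamma .
\]
This completes the proof of \eqref{hbound}.
\end{proof}

We now fix $k_0$ so that Proposition \ref{approx} holds, and \eqref{Ubound} holds with $k=N+2$.

\section{Uniform Estimate and Global Solutions}

Let $(F_\eps,E_\eps)$ be a local solution, and write
\[
F_\eps=F^a+\eps R,\qquad E_\eps=E^a+\eps e,\qquad z=(a,b,c)=\mm R\in\RR\times\RR^3\times\RR .
\]
Subtracting \eqref{errors} from \eqref{VPB} gives
\begin{gather}
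\begin{aligned}
\p_tR+v\cdot\nabla R&+E_\eps\cdot\nabla_vR+e\cdot\nabla_vF^a+\tfrac1\eps L_UR\\
&=Q(R,R)+2Q(G+\tfrac1\eps\Psi^\eps,R)+h,
\end{aligned}\label{Req}\\
\p_te=-\Pi b+h_0,\qquad \dv e=a,\qquad \Pi e=e .\label{eeq}
\end{gather}

\subsection{Macro-Micro Decomposition}
Let $J$ be the Fourier projection on $\{|\xi|\le1/\eps\}$. Put $z^\flat=Jz$ and $z^\sharp=z-z^\flat$, and define $q$ by
\begin{equation}\label{decomposition}
R=M'(U)z^\flat+M'(0)z^\sharp+q=\mu\phi\cdot z+K(U)z^\flat+q .
\end{equation}
Then $\pP q=0$. With $m(\xi)=\min(|\xi|,1/\eps)$, the energy and the dissipation rates are
\begin{gather*}
\cE^2=\|z\|_{H^N}^2+\|e\|_{H^N}^2+\|q\|_N^2\sim\|R\|_N^2+\|e\|_{H^N}^2,\\
\cC=\|m(D)(z,e)\|_{H^N},\qquad \cD=\|q\|_{N,+},\qquad \DD^2=\frac1\eps\cD^2+\eps\,\cC^2 .
\end{gather*}
We write $\cD^2=\sum_{j=0}^N\cD_j^2$, where $\cD_j^2$ collects the terms with $|\beta|=j$. Since $m(\xi)\ge|\xi|/\jb\xi$,
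\begin{equation}\label{Cbound}
\|\nabla(z,e)\|_{H^{N-1}}+\|\nabla z^\flat\|_{H^N}+\tfrac1\eps\|z^\sharp\|_{H^N}\lesssim\cC,
\qquad \cC\cD+\cD^2\lesssim\DD^2 .
\end{equation}
In the lemmas below we assume $\cE\le1$. All error terms will be bounded by
\[
\cR=\gamma\,\cE+\eps\zeta^2+(\delta+\cE)\DD^2 .
\]
By \eqref{Ubound}, the coefficients $U$, $\p_tU$ and $E^a$ are $O(\gamma_0)$ in $W^{N+2,\infty}$, and $\gamma_0\le\min(\delta,\gamma)$. We set $\tilde A_j=A_j(U)-A_j(0)$, and sum over repeated $j$.

\begin{lemma}\label{system}
The components $z$ and $q$ solve
\begin{gather}
\p_tz+A_j(0)\p_jz+\tilde A_j\p_jz^\flat+\p_j\mm(v_jq)-(0,e,0)=Z_1+\eps Z_2,\label{macro}\\
\p_tq+(\iI-\pP)\,v\cdot\nabla(\mu\phi\cdot z+q)+E_\eps\cdot\nabla_vq+\tfrac1\eps L_Uq=\cT,\label{micro}
\end{gather}
where $Z_2=(0,ae,\sqrt{2/3}\,e\cdot b)$ and
\begin{equation}\label{sources}
\|Z_1\|_{H^N}\lesssim\gamma,\qquad \|Z_2\|_{H^N}\lesssim\cE\min(\cC,\cE),\qquad \eps\|\cT\|_{N,-}^2\lesssim\cR .
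\end{equation}
\end{lemma}

\begin{proof}
Apply $\mm$ to \eqref{Req}. We have $\mm(v_jR)=A_j(0)z+\tilde A_jz^\flat+\mm(v_jq)$, $\mm(e\cdot\nabla_v\mu)=-(0,e,0)$ and $\mm(e\cdot\nabla_vR)=-Z_2$. Also $\mm\nabla_vf=0$ whenever $\mm f=0$. This gives \eqref{macro} with
\[
Z_1=\mm h-(\p_j\tilde A_j)z^\flat-\mm\big\{E^a\cdot\nabla_vR+e\cdot\nabla_v(M(U)-\mu)\big\}.
\]
The bounds on $Z_1$ and $Z_2$ follow from \eqref{hbound} and \eqref{sobolev}.

Next apply $\iI-\pP$ to \eqref{Req}. By Lemma \ref{maxwellian}, $L_UR=L_Uq+(L_U-L)M'(0)z^\sharp$. We obtain \eqref{micro} with $\cT=\cT_1+\cT_2+\cT_3+Q(R,R)$, where
\begin{align*}
\cT_1&=-\p_t(Kz^\flat)-(\iI-\pP)\,v\cdot\nabla(Kz^\flat)-\tfrac1\eps(L_U-L)M'(0)z^\sharp,\\
\cT_2&=-(\iI-\pP)\big\{E_\eps\cdot\nabla_v(\mu\phi\cdot z+Kz^\flat)+e\cdot\nabla_v(F^a-\mu)\big\},\\
\cT_3&=2Q(G+\tfrac1\eps\Psi^\eps,R)+(\iI-\pP)h .
\end{align*}
The operator $J\p_j$ has norm at most $1/\eps$, so \eqref{macro} gives
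\[
\|\p_tz^\flat\|_{H^N}\lesssim1+\gamma+\cC+\tfrac1\eps\cD .
\]
Since $K$ and $L_U-L$ vanish at $U=0$, this and \eqref{Cbound} yield
\[
\|\cT_1\|_{N,-}\lesssim\gamma+\delta\big(\cC+\tfrac1\eps\cD\big).
\]
By \eqref{sobolev} and \eqref{layer}, $\|\cT_2\|_{N,-}\lesssim\gamma+\eps\cE\cC$. Since $\|R\|_{N,+}\lesssim\cE+\cD$ and $\gamma\lesssim\delta/\eps$,
\[
\|\cT_3\|_{N,-}\lesssim\gamma(\cE+\cD)+\zeta\lesssim\zeta+\tfrac\delta\eps\cD .
\]

A derivative of $Q(R,R)$ of order at most $N$ is a sum of terms $Q(R_1,R_2)$, where $R_1$ and $R_2$ are derivatives of $R$ of orders at most $N/2\le N-2$ and $N$. By \eqref{decomposition}, \eqref{sobolev} and \eqref{Cbound},
\[
\sup_x|R_1|_+\lesssim\cC+\cD,\qquad \sup_x|R_1|_0\lesssim\min(\cE,\cC+\cD).
\]
Also $\|R_2\|_0\lesssim\cE$ and $\|R_2\|_{0,+}\lesssim\cE+\cD$. Hence \eqref{bilinear} gives, as in \cite{JXZ},
\[
\|Q(R,R)\|_{N,-}\lesssim\cE(\cC+\cD).
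\]
Altogether $\|\cT\|_{N,-}\lesssim\zeta+(\delta+\cE)(\cC+\frac1\eps\cD)$. As $\eps(\cC+\frac1\eps\cD)^2\le2\DD^2$, the lemma follows.
\end{proof}

\subsection{Microscopic Energy Estimates}
In the computations below, derivatives of $R$ of order $N+1$ occur only through the transport operator. The integrations by parts that remove them are justified by mollification.

We first note that, for $|\alpha|+|\beta|\le N$,
\begin{equation}\label{vlasov}
\big|(\p^\alpha_\beta(E_\eps\cdot\nabla_vq),\p^\alpha_\beta q)\big|
\lesssim\big(\|E^a\|_{W^{N,\infty}}+\eps\|e\|_{H^N}\big)\|q\|_{N,+}^2\lesssim\cR .
\end{equation}
Indeed, if no derivative falls on $E_\eps$, integration by parts in $v$ produces the factor $\frac12E_\eps\cdot v$, which the norm $|\cdot|_+$ controls. In the other terms $q$ carries at most $N$ derivatives. We put the field in $L^\infty_x$, unless $e$ carries more than $N-2$ derivatives. In that case $q$ carries at most two, and we put $q$ in $L^\infty_x$.

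By \eqref{bilinear}, we also have
\begin{equation}\label{LU}
\tfrac1\eps\big|(\p^\alpha_\beta(L_U-L)q,\p^\alpha_\beta q)\big|\lesssim\tfrac\delta\eps\cD^2\lesssim\cR .
\end{equation}

\begin{lemma}\label{x-estimate}
The functional
\begin{align*}
\EE_0={}&\frac12\sum_{|\alpha|\le N}\Big\{\|\p^\alpha(z,e)\|_{L^2}^2+\|\p^\alpha q\|_0^2
+\big((\Sigma(U)-I)\p^\alpha z^\flat,\p^\alpha z^\flat\big)\Big\}\\
&-\frac\eps{\sqrt6}\int c|b|^2\,\dd x
\end{align*}
satisfies $\ddt\EE_0+\frac\lambda\eps\cD_0^2\le C\cR$.
\end{lemma}

\begin{proof}
Fix $\alpha$ and put $y=\p^\alpha z^\flat$, so that $\|y\|_{L^2}\lesssim\cE$ and $\|\nabla y\|_{L^2}\lesssim\cC$.

\medskip\noindent{\bf (a) The terms with constant coefficients.}
Apply $\p^\alpha$ to \eqref{macro}, \eqref{eeq} and \eqref{micro}, and test with $\p^\alpha z$, $\p^\alpha e$ and $\p^\alpha q$. The transport terms with constant coefficients add up to $(v\cdot\nabla f,f)=0$, with $f=\p^\alpha(\mu\phi\cdot z+q)$. The terms $(\p^\alpha e,\p^\alpha b)$ cancel because $\Pi e=e$.

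The terms with $Z_1$, $h_0$ and $[\p^\alpha,\tilde A_j]\p_jz^\flat$ are $O(\gamma\cE)$. By \eqref{Cbound}, $|(\tilde A_j\p_jy,\p^\alpha z^\sharp)|\lesssim\delta\eps\cC^2$. We treat $\cT$ by Young's inequality and \eqref{sources}. With \eqref{coercive}, \eqref{vlasov} and \eqref{LU}, this gives
\begin{multline}\label{stepa}
\frac12\ddt\big\{\|\p^\alpha(z,e)\|_{L^2}^2+\|\p^\alpha q\|_0^2\big\}+\frac\lambda\eps\|\p^\alpha q\|_{0,+}^2\\
\le-(\tilde A_j\p_jy,y)+\eps(\p^\alpha Z_2,\p^\alpha z)+C\cR .
\end{multline}

\medskip\noindent{\bf (b) The symmetrizer.}
Put $w=(\Sigma(U)-I)y$. Then $\|w\|_{L^2}\lesssim\gamma_0\cE$ and $\|\nabla w\|_{L^2}\lesssim\gamma_0(\cE+\cC)$. Applying $J\p^\alpha$ to \eqref{macro} gives
\[
\p_ty=-A_j(U)\p_jy+(1-J)(\tilde A_j\p_jy)-\p_jJ\p^\alpha\mm(v_jq)+O_{L^2}(1+\gamma).
\]
We test with $w$. The last term contributes $O(\gamma\cE)$. Since $\|(1-J)w\|_{L^2}\le\eps\|\nabla w\|_{L^2}$, the second contributes at most $C\eps\gamma_0^2(\cE+\cC)\cC\lesssim\cR$. After an integration by parts, the third contributes at most
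\[
C\gamma_0(\cE+\cC)\|q\|_N\lesssim\gamma\cE+\delta\cC\cD\lesssim\cR .
\]
As $\p_t\Sigma(U)=O(\gamma_0)$, we get $\frac12\ddt(w,y)\le-(A_j(U)\p_jy,w)+C\cR$.

The main term here and the first term on the right of \eqref{stepa} add up to
\[
-\big(\{\Sigma(U)A_j(U)-A_j(0)\}\p_jy,y\big).
\]
The matrix in braces is symmetric by Lemma \ref{maxwellian}. After an integration by parts, this expression is $O(\gamma_0\cE^2)$.

\medskip\noindent{\bf (c) The work of the field.}
If $\alpha\ne0$, then $\eps|(\p^\alpha Z_2,\p^\alpha z)|\lesssim\eps\cE\cC^2\lesssim\cR$. For $\alpha=0$,
\[
(Z_2,z)=\int a\,e\cdot b\,\dd x+\sqrt{2/3}\int c\,e\cdot b\,\dd x .
\]
The first integral is at most $\|\dv e\|_{L^2}\|e\|_{L^3}\|b\|_{L^6}\lesssim\cE\cC^2$. For the second, \eqref{macro} gives $\|\p_tz-(0,e,0)\|_{L^2}\lesssim\cC+\cD+\gamma$, while $\||z|^2\|_{L^2}\lesssim\cE\min(\cC,\cE)$. Hence
\[
\eps\Big|\frac1{\sqrt6}\ddt\int c|b|^2\dd x-\sqrt{2/3}\int c\,e\cdot b\,\dd x\Big|
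\lesssim\eps\cE\cC(\cC+\cD)+\gamma\cE^2\lesssim\cR .
\]
Summing over $\alpha$ proves the lemma.
\end{proof}

\begin{lemma}\label{v-estimate}
For $1\le j\le N$, let $\EE_j=\frac12\sum\|\p^\alpha_\beta q\|_0^2$, where the sum is over $|\beta|=j$ and $|\alpha|\le N-j$. Then
\[
\ddt\EE_j+\frac\lambda\eps\cD_j^2\le C\Big\{\frac1\eps\sum_{i<j}\cD_i^2+\eps\,\cC^2+\cR\Big\}.
\]
\end{lemma}

\begin{proof}
Apply $\p^\alpha_\beta$ to \eqref{micro} and test with $\p^\alpha_\beta q$. The collision and field terms are covered by \eqref{coercive-v}, \eqref{LU} and \eqref{vlasov}. The term $v\cdot\nabla\p^\alpha_\beta q$ gives zero. As $|\alpha|\le N-1$, the other transport terms satisfy
\begin{gather*}
\|\p^\alpha_\beta(\iI-\pP)v\cdot\nabla(\mu\phi\cdot z)\|_0\lesssim\cC,\qquad
\|\p^\alpha_\beta\pP(v\cdot\nabla q)\|_0\lesssim\cD_0,\\
\|[\p_v^\beta,v\cdot\nabla]\p^\alpha q\|_0\lesssim\cD_{j-1}.
\end{gather*}
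Together with $\cT$, they contribute at most $C(\cC+\cD_0+\cD_{j-1}+\|\cT\|_{N,-})\cD_j$. Young's inequality and \eqref{sources} finish the proof.
\end{proof}

\subsection{Macroscopic Energy Estimate}
We recover $\eps\cC^2$ by the interaction functional of \cite{JXZ}. We insert the multiplier $\jb{\eps\xi}^{-2}$ so that it can be used at the top order.

\begin{lemma}\label{macro-estimate}
There is a functional $\mathcal I$ with $|\mathcal I|\lesssim\cE^2$ and
\[
\ddt\mathcal I+\lambda\eps\,\cC^2\le C\Big\{\frac1\eps\cD_0^2+\cR\Big\}.
\]
\end{lemma}

\begin{proof}
Let $\Theta=\int\mathsf Aq\,\dd v$ and $\Xi=\int\mathsf Bq\,\dd v$, and put
\[
r_1=Z_1+\eps Z_2-\tilde A_j\p_jz^\flat,\qquad
r_2=\int(\mathsf A,\mathsf B)\big\{\cT-E_\eps\cdot\nabla_vq-\tfrac1\eps L_Uq\big\}\dd v .
\]
In the field term we integrate by parts in $v$. Then \eqref{sources} and \eqref{bilinear} give
\begin{equation}\label{r12}
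\eps\|(r_1,r_2)\|_{H^N}^2\lesssim\tfrac1\eps\cD_0^2+\cR .
\end{equation}

Take the Fourier transform in $x$, and set $r=\jb\xi|\hat q|_0+|\hat r_1|+|\hat r_2|$. Equation \eqref{macro} and the moments of \eqref{micro} become
\begin{align*}
\p_t\hat a+i\xi\cdot\hat b&=O(r),\\
\p_t\hat b+i\xi(\hat a+\sqrt{2/3}\,\hat c)-\hat e&=O(r),\\
\p_t\hat c+\sqrt{2/3}\,i\xi\cdot\hat b&=O(r),\\
\p_t\hat\Theta+i\big(\xi\otimes\hat b+\hat b\otimes\xi-\tfrac23(\xi\cdot\hat b)I\big)&=O(r),\\
\p_t\hat\Xi+\tfrac5{\sqrt6}\,i\xi\hat c&=O(r).
\end{align*}
Moreover $\jb\xi(|\hat\Theta|+|\hat\Xi|)\lesssim r$. By \eqref{eeq}, $i\xi\hat a\cdot\overline{\hat e}=-|\hat a|^2=-|\xi|^2|\hat e|^2$. Hence
\[
I_1=\re\big\{i\xi\otimes\hat b:\overline{\hat\Theta}+i\xi\hat c\cdot\overline{\hat\Xi}\big\},\qquad
I_2=\re\big\{i\xi\hat a\cdot\overline{\hat b}\big\}
\]
satisfy
\begin{align*}
\p_tI_1&\le-|\xi|^2(|\hat b|^2+|\hat c|^2)+Cr\big(|\xi||\hat z|+|\xi||\hat e|+r\big),\\
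\p_tI_2&\le-|\xi|^2\big(\tfrac12|\hat a|^2+|\hat e|^2\big)+|\xi|^2(|\hat b|^2+|\hat c|^2)+Cr|\xi||\hat z| .
\end{align*}
It follows that $\p_t(I_1+\frac12I_2)+\frac18|\xi|^2(|\hat z|^2+|\hat e|^2)\le Cr^2$. Define
\[
\mathcal I=\eps\int\frac{\jb\xi^{2N}}{\jb{\eps\xi}^2}\,\big(I_1+\tfrac12I_2\big)\,\dd\xi .
\]
We have $\eps|\xi|\le\jb{\eps\xi}^2$, which gives $|\mathcal I|\lesssim\cE^2$. We also have $|\xi|/\jb{\eps\xi}\sim m(\xi)$ and $\jb\xi\le\jb{\eps\xi}/\eps$. With \eqref{r12}, these give the differential inequality.
\end{proof}

We can now combine the three lemmas.

\begin{theorem}[Global Energy Estimate]\label{global}
There are $\delta_1,C_1>0$, independent of $\eps$ and $t_1$, such that if $\delta\le\delta_1$ and $\cE\le\delta_1$ on $[0,t_1]$, then
\begin{equation}\label{global-estimate}
\sup_{0\le t\le t_1}\cE^2(t)+\int_0^{t_1}\Big(\frac1\eps\cD^2+\eps\,\cC^2\Big)\dd t\le C_1\big(\cE^2(0)+\delta^2\big).
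\end{equation}
\end{theorem}

\begin{proof}
Let $\EE=\EE_0+\eta\,\mathcal I+\sum_{j=1}^N\eta^{j+1}\EE_j$. For a fixed small $\eta>0$, Lemmas \ref{x-estimate}--\ref{macro-estimate} give $\ddt\EE+\lambda\DD^2\le C\cR$. If $\delta_1$ is small, then $\EE\sim\cE^2$, and the term $(\delta+\cE)\DD^2$ of $\cR$ is absorbed on the left. Thus
\[
\ddt\EE+\frac\lambda2\DD^2\le C(\gamma\,\cE+\eps\zeta^2).
\]
By \eqref{integrable}, the left side of \eqref{global-estimate} is at most $C(\cE^2(0)+\delta\sup\cE+\delta^2)$. Young's inequality gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{theorem1}}
By \eqref{data} and \eqref{close}, $\cE(0)\lesssim\delta$. For small $\delta_0$, Proposition \ref{local} gives a nonnegative local solution, and $\cE$ is continuous in time.

As long as $\cE\le\delta_1$, Theorem \ref{global} gives $\cE\le C_2\delta$. By \eqref{Ubound} and \eqref{layer}, we then have
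\[
\|F_\eps-\mu\|_N+\|E_\eps\|_{H^N}\le C_3\delta .
\]
The constants $C_2$ and $C_3$ depend only on $N$ and $p$. Choose $\delta_0\le\delta_1$ so that $C_2\delta_0\le\delta_1/2$ and $C_3\delta_0\le\delta_*$. Then $\cE$ never reaches $\delta_1$, and Proposition \ref{local} can be applied repeatedly with the same time step $t_\eps$. The solution is therefore global, unique and nonnegative, and
\[
\sup_{t\ge0}\big\{\|F_\eps-F^a\|_N+\|E_\eps-E^a\|_{H^N}\big\}\lesssim\eps\delta .
\]
Together with \eqref{close}, \eqref{layer} and $\mm\Psi^\eps=0$, this gives \eqref{main1} and \eqref{main2}. \qed

\section{Limit to the Euler--Poisson Equations}

\subsection{Convergence for All Time}
It remains to compare $V=e^{-\eps t\Lambda}W$ with $W$. By Lemma \ref{semigroup} and $p>1$,
\[
\|V-W\|_{W^{1,\infty}}\lesssim\eps t\,\delta\jb t^{-p}\le\eps\delta,\qquad
\|V-W\|_{H^{N+1}}\lesssim\eps t\,\delta .
\]
The Maxwellian $M[W]$ is a smooth function of $(\dv E,u)$ with values in $Y^N_+$. Hence
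\[
\sup_x|M[V]-M[W]|_0\lesssim\eps\delta,\qquad \|M[V]-M[W]\|_N\lesssim\eps t\,\delta .
\]
Parts (i) and (ii) of Theorem \ref{theorem2} now follow from \eqref{main1}, \eqref{main2} and the embedding $H^2\subset L^\infty$.

\subsection{Sharpness}
Suppose that $W\not\equiv0$. The formula for $\cF$ gives
\[
\en{\Pi\cF(W)}\lesssim\|W\|_{W^{2,\infty}}\en W\lesssim\gamma_0\en W .
\]
Since $\cA$ is skew and $\gamma_0$ is integrable, Gronwall's lemma gives $\en{W(t)}\sim\en{W(0)}>0$ for all $t$. By \eqref{EP2}, $e^{-t\cA}W(t)$ converges in this norm as $t\to\infty$, and its limit $W_\infty$ is not zero.

\medskip\noindent{\bf The rate.}
Assume that $\sup_{t\ge1,\,x}|F_\eps-M[W]|_0=o(\eps)$ along a sequence $\eps\to0$. Since $\|Q(f,g)\|_{L^1_v}\lesssim|f|_0|g|_0$,
\[
\tfrac1\eps Q(F_\eps,F_\eps)=\tfrac1\eps Q(F_\eps-M[W],F_\eps+M[W])\to0
\]
in $L^1_v$, uniformly in $t\ge1$ and $x$. We also know that $E_\eps\to E$ uniformly. Passing to the limit in \eqref{VPB} in the sense of distributions, we find
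\[
(\p_t+v\cdot\nabla+E\cdot\nabla_v)\log M[W]=0\qquad\text{for }t>1 .
\]
The left side is a polynomial in $v$ with cubic part $|v|^2v\cdot\nabla T/(2T^2)$, where $T=n^{2/3}$. Hence $\nabla n=0$. As $n-1\in L^2$, we get $n=1$ and $E=0$, and then $u=-\p_tE=0$. This contradicts $\en{W(t)}>0$.

\medskip\noindent{\bf The time scale.}
The group $e^{t\cA}$ is isometric and commutes with $\Lambda$. At $t=\tau/\eps$ we therefore have, as $\eps\to0$,
\[
\en{W-V}=\en{(1-e^{-\tau\Lambda})e^{-t\cA}W(t)}\longrightarrow\en{(1-e^{-\tau\Lambda})W_\infty}.
\]
The limit is positive because $\Lambda(\xi)>0$ for $\xi\ne0$.

For a gradient field, $\|\omega E\|_{L^2}^2=\|E\|_{L^2}^2+\frac53\|\dv E\|_{L^2}^2$. The density and the velocity of a Maxwellian near $\mu$ are Lipschitz functions of its moments. Hence
\[
\en{W-V}\lesssim\|M[W]-M[V]\|_0+\|E-e^{-\tau\Lambda}E\|_{L^2}.
\]
By \eqref{main1} and \eqref{main2}, the right side differs from $\|F_\eps-M[W]\|_0+\|E_\eps-E\|_{L^2}$ by a quantity that tends to zero with $\eps$. This proves (iii) and completes the proof of Theorem \ref{theorem2}. \qed

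\begin{thebibliography}{99}

\bibitem{Caf} R. E. Caflisch, {\it The fluid dynamic limit of the nonlinear Boltzmann equation.} Comm. Pure Appl. Math. {\bf 33} (1980), 651--666.

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, {\it The Mathematical Theory of Dilute Gases.} Springer, New York, 1994.

\bibitem{CKK} M. Choe, M.-J. Kang and C. Kim, {\it Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks.} arXiv:2605.24392.

\bibitem{DYY} R. Duan, D. Yang and H. Yu, {\it Compressible Euler--Maxwell limit for global smooth solutions to the Vlasov--Maxwell--Boltzmann system.} Math. Models Methods Appl. Sci. {\bf 33} (2023).

\bibitem{DY} R. Duan and T. Yang, {\it Stability of the one-species Vlasov--Poisson--Boltzmann system.} SIAM J. Math. Anal. {\bf 41} (2010), 2353--2387.

\bibitem{GPS} F. Golse, B. Perthame and C. Sulem, {\it On a boundary layer problem for the nonlinear Boltzmann equation.} Arch. Ration. Mech. Anal. {\bf 103} (1988), 81--96.

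\bibitem{G98} Y. Guo, {\it Smooth irrotational flows in the large to the Euler--Poisson system in $\RR^{3+1}$.} Comm. Math. Phys. {\bf 195} (1998), 249--265.

\bibitem{G02} Y. Guo, {\it The Vlasov--Poisson--Boltzmann system near Maxwellians.} Comm. Pure Appl. Math. {\bf 55} (2002), 1104--1135.

\bibitem{G04} Y. Guo, {\it The Boltzmann equation in the whole space.} Indiana Univ. Math. J. {\bf 53} (2004), 1081--1094.

\bibitem{GJ} Y. Guo and J. Jang, {\it Global Hilbert expansion for the Vlasov--Poisson--Boltzmann system.} Comm. Math. Phys. {\bf 299} (2010), 469--501.

\bibitem{GX} Y. Guo and Q. Xiao, {\it Global Hilbert expansion for the relativistic Vlasov--Maxwell--Boltzmann system.} Comm. Math. Phys. {\bf 384} (2021), 341--401.

\bibitem{JXZ} N. Jiang, C.-J. Xu and H. Zhao, {\it Incompressible Navier--Stokes--Fourier limit from the Boltzmann equation: classical solutions.} Indiana Univ. Math. J. {\bf 67} (2018), 1817--1855; arXiv preprint, 2014.

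\bibitem{Kaw} S. Kawashima, {\it The Boltzmann equation and thirteen moments.} Japan J. Appl. Math. {\bf 7} (1990), 301--320.

\bibitem{Lac} M. Lachowicz, {\it On the initial layer and the existence theorem for the nonlinear Boltzmann equation.} Math. Methods Appl. Sci. {\bf 9} (1987), 342--366.

\bibitem{LYY} T.-P. Liu, T. Yang and S.-H. Yu, {\it Energy method for Boltzmann equation.} Phys. D {\bf 188} (2004), 178--192.

\bibitem{Nis} T. Nishida, {\it Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation.} Comm. Math. Phys. {\bf 61} (1978), 119--148.

\bibitem{RS} F. Rousset and C. Sun, {\it Stability of equilibria uniformly in the inviscid limit for the Navier--Stokes--Poisson system.} Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire {\bf 38} (2021), 1255--1294.

\bibitem{Sha} J. Shatah, {\it Normal forms and quadratic nonlinear Klein--Gordon equations.} Comm. Pure Appl. Math. {\bf 38} (1985), 685--696.

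\bibitem{Sid} T. C. Sideris, {\it Formation of singularities in three-dimensional compressible fluids.} Comm. Math. Phys. {\bf 101} (1985), 475--485.

\bibitem{XZ} Z. Xin and H. Zeng, {\it Convergence to rarefaction waves for the nonlinear Boltzmann equation and compressible Navier--Stokes equations.} J. Differential Equations {\bf 249} (2010), 827--871.

\end{thebibliography}
\end{document}
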